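# Singularities of the Quantum Cohomology of $CP^2$ and a Disproof of Bridgeland's Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** All the poles of the Painlevé VI transcendent of the quantum cohomology of $CP^2$ are determined on the universal covering of $\mathbb C\setminus\{0,1\}$. They correspond one to one to explicit systems of curves on the four-punctured sphere, and so do all the singular points of the Frobenius manifold. The description of the poles extends to an open set of solutions of $PVI_\mu$, for every integer $\mu$. The branch points of the manifold are then shown to contradict Bridgeland's conjecture, which identifies it with a space of stability conditions on local $CP^2$.

## 1 Introduction

Semisimple Frobenius manifolds of dimension three are governed by the equation [6]
$$
y''=\frac12\Big[\frac1y+\frac1{y-1}+\frac1{y-x}\Big]y'^2-\Big[\frac1x+\frac1{x-1}+\frac1{y-x}\Big]y'
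+\frac{y(y-1)(y-x)}{2x^2(x-1)^2}\Big[(2\mu-1)^2+\frac{x(x-1)}{(y-x)^2}\Big],
$$
called $PVI_\mu$. Its solutions are meromorphic on the universal covering $\mathcal T$ of $\mathbb C\setminus\{0,1\}$. One solution of $PVI_{-1}$ gives the analytic continuation of the quantum cohomology of $CP^2$.

Guzzetti [16] located the poles of this solution near a critical point, for bounded $\arg x$. They form two sequences which approach a ray. Poles on the whole of $\mathcal T$ were described for the solutions of Picard and Hitchin, which are expressed by elliptic functions [3]. Poles of real solutions on a real interval were counted in [10].

For the Frobenius manifold itself, the singular point which has been studied is the one on the boundary of convergence of Kontsevich's series [5, 15, 17]. It controls the growth of the numbers of plane curves of every genus [13].

Bridgeland [4] proposed a global description of the manifold. He conjectured that a space of stability conditions on the canonical bundle of $CP^2$ is isomorphic to a dense open part of it, the central charges becoming Dubrovin's twisted periods. The corresponding picture on the small quantum cohomology locus was established by Bayer and Macrì [1].

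In this paper we list all the poles of the transcendent and all the singular points of the manifold, and we disprove the conjecture.

### 1.1 Poles on the Universal Covering and main Results of the Paper

Let $S$ be an oriented sphere with punctures $p_0,p_1,p_2,p_\infty$. We regard $\mathcal T$ as its Teichmüller space. A point $\tau\in\mathcal T$ is a marked surface $\mathbb C\setminus\{u_0,u_1,u_2\}$ up to affine maps, and $x=(u_2-u_0)/(u_1-u_0)$.

A *multicurve* is an isotopy class of finite disjoint unions of essential simple curves on $S$. Each curve is either closed and non-peripheral, or an arc between punctures. Parallel copies and the empty union are allowed. The *type* $(k_0,k_1,k_2;k_\infty)$ of a multicurve records its number of ends at each puncture.

A representation $\rho$ of $\pi_1(S)$ is *Fuchsian* if it is the holonomy of a complete hyperbolic metric of finite area on $S$. It is *quasi-Fuchsian* if it is a quasiconformal conjugate of a Fuchsian one. The quasi-Fuchsian representations form an open set of monodromy data of $PVI_\mu$, $\mu\in\mathbb Z$.

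For Fuchsian $\rho$, *grafting* along a multicurve $L$ is the following operation. Cut the hyperbolic plane along the lifts of the geodesics of $L$. Along a geodesic of multiplicity $m$, insert the sector of angle $2\pi m$ whose vertices are its two endpoints. The quotient by $\pi_1(S)$ defines a point $\mathrm{gr}(L)\in\mathcal T$.

**Theorem 1.** *Let $\mu\in\mathbb Z$ and $|2\mu-1|=2n-1$. Let $y$ be the solution of $PVI_\mu$ with quasi-Fuchsian monodromy $\rho$.*

*(a) The poles of $y$ on $\mathcal T$ correspond one to one to the multicurves of types $(0,0,0;2n-2)$ and $(0,0,0;2n)$.*

*(b) The points where $y=0,1,x$ correspond one to one to the multicurves of types $(1,0,0;2n-1)$, $(0,1,0;2n-1)$, $(0,0,1;2n-1)$ respectively.*

*If $\rho$ is Fuchsian, the point labelled by $L$ is $\mathrm{gr}(L)$.*

To make the labels explicit, write $S$ as the quotient of $\mathbb R^2\setminus\mathbb Z^2$ by the half-turns about lattice points, with $p_\infty$ at the origin. Each slope $r\in\mathbb Q\cup\{\infty\}$ gives three curves:

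- the closed curve $c_r$ of slope $r$;
- the arc $a_r$ of slope $r$ from $p_\infty$ to another puncture;
- the arc $\ell_r$ which starts at $p_\infty$, goes around $a_r$, and returns to $p_\infty$.

**Theorem 2.** *The monodromy of the transcendent of $CP^2$ is the Fuchsian group which uniformizes $\mathbb C\setminus\{\lambda^3=27\}$. Let $r$ run over all slopes and $k$ over the integers $\ge0$.*

*(a) The poles of the transcendent on $\mathcal T$ are the pairwise distinct points*
$$\mathrm{gr}(\ell_r+kc_r),\qquad \mathrm{gr}(2\ell_r+kc_r),\qquad \mathrm{gr}(\ell_r+\ell_{r'}),$$
*where $\{r,r'\}$ runs over the pairs of Farey neighbours.*

*(b) The Frobenius structure is singular exactly over the pairwise distinct points $\mathrm{gr}(\ell_r+kc_r)$ and $\mathrm{gr}(a_r+kc_r)$. Over the former, the isomonodromic system has a pole. Over the latter it is holomorphic, and the map from canonical to flat coordinates has a fold.*

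We call the points $\mathrm{gr}(a_r+kc_r)$ the *branch points*.

**Remark.** The curve $c_r$ has trace $2-9m^2$, with $m$ a Markov number. For $m=1$ its length is $4\pi\nu$, where $\nu=\frac2\pi\ln\frac{1+\sqrt5}2$. One more copy of $c_r$ then inserts an annulus of modulus $1/(2\nu)$. This agrees with the ratio $e^{-\pi/\nu}$ between consecutive poles in [16].

We now recall the conjecture. Let $\mathcal B$ be the universal covering of the space of four distinct points $(u_0,u_1,u_2,\lambda)$ of $\mathbb C$ modulo affine maps. Its base point $o$ is $u_i=3\omega^i$, $\lambda=0$, with $\omega^3=1$; this is the origin of quantum cohomology. Let $\mathcal N\subset\mathcal B$ be the open set where the Frobenius structure is regular. The homogeneous twisted periods, defined in Section 3, give a local isomorphism
$$
W:\mathcal N\to\mathbb A^2=\{z_0+z_1+z_2=\sqrt{-1}\}.
$$

Let $\mathrm{Stab}^0$ be the space of stability conditions constructed in [4], normalized so that a point of $CP^2$ has central charge $\sqrt{-1}$. We use only the following facts from [4].

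- **(S1)** The central charge $\mathcal Z:\mathrm{Stab}^0\to\mathbb A^2$ is a local homeomorphism.
- **(S2)** Every heart occurring in $\mathrm{Stab}^0$ has finite length and three simple objects. Every normalized central charge which sends them to the open upper half-plane gives a point of $\mathrm{Stab}^0$.

For the standard heart, (S2) gives the chamber $\mathcal D=\{\mathrm{Im}\,z_i>0,\ i=0,1,2\}$. Its centre $\sigma_0$, where all $z_i=\sqrt{-1}/3$, is the orbifold point.

Bridgeland's conjecture [4, §1] asserts that there is an isomorphism $F$ of $\mathrm{Stab}^0$ onto a dense open subset of $\mathcal N$ such that $W\circ F=\mathcal Z$.

**Theorem 3.** *The conjecture is false. More precisely:*

*(i) No continuous map $F:\mathrm{Stab}^0\to\mathcal N$ with $W\circ F=\mathcal Z$ has dense image.*

*(ii) There is no continuous map $F:\mathcal D\to\mathcal N$ with $W\circ F=\mathcal Z$ and $F(\sigma_0)=o$.*

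The condition $F(\sigma_0)=o$ is the one required by mirror symmetry. It is also forced if $F$ respects the cyclic symmetry of order three, whose only fixed point in $\mathcal B$ is $o$. Thus dropping density and injectivity does not repair the conjecture: the map fails to exist on the first chamber. The obstruction in (ii) is the singular point of Kontsevich's series. We do not decide whether there are maps which have neither dense image nor this normalization.

Two ideas used below are not new. The link between poles of PVI and Heun equations is classical; see [8, 10]. The classification of projective structures with Fuchsian holonomy on closed surfaces is due to Goldman [12], following Faltings [11]. Proposition 2 adapts it to punctures; for grafting along arcs see also [14].

Section 2 relates the poles to the monodromy, and Section 3 treats $CP^2$. The remaining sections contain the proofs.

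## 2 Parameterization in terms of Monodromy Data

Let $\rho$ be quasi-Fuchsian. It is irreducible, and it lifts to $SL_2(\mathbb C)$ so that the four local monodromies are nontrivial unipotent matrices. We fix this lift. Consider the system with monodromy $\rho$
$$
\frac{dY}{d\lambda}=\sum_{i=0}^2\frac{A_i}{\lambda-u_i}\,Y,\qquad A_i\ \text{nilpotent},\qquad \sum_iA_i=\mathrm{diag}(-n,n),\quad n\ge1. \tag{1}
$$
For $u=(0,1,x)$, the zeros of the upper and lower off-diagonal entries of the coefficient are the solutions of $PVI_\mu$ with monodromy $\rho$. They have $|2\mu-1|=2n-1$ and $2n+1$ respectively [9].

A *Heun structure of type $(k_0,k_1,k_2;k_\infty)$* on $\tau$ is a locally injective meromorphic function $f$ on the universal covering of $\mathbb C\setminus\{u_i\}$, with monodromy $\rho$, which satisfies the following condition. At each puncture $p_i$, after a Möbius map which makes the local monodromy a translation, $df$ has a pole of order $k_i+1$.

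Let $w$ be a holomorphic $\mathbb C^2$-valued function on the same covering, with monodromy $\rho$. At a puncture, use the coordinate $\zeta=\lambda-u_i$ or $\zeta=1/\lambda$. In a suitable constant basis,
$$w=(g,\ h+g\ln\zeta),$$
with $g,h$ single valued. Let $\mathcal W_n$ be the space of those $w$ for which $g,h$ are holomorphic at each $u_i$, while at infinity $\mathrm{ord}\,g\ge n$ and $\mathrm{ord}\,h\ge1-n$. Put $P=\prod(\lambda-u_i)$.

**Proposition 1.** *(a) The space $\mathcal W_n$ has dimension one, with a generator $w^{(n)}$ locally holomorphic in $u$. One has $w^{(n)}\wedge dw^{(n)}=q\,d\lambda/P$, where $q\neq0$ is a polynomial of degree at most one. Let $y_n$ be its zero, with $y_n=\infty$ if $q$ is constant.*

*(b) $y_n=\infty$ if and only if $\tau$ carries a Heun structure of type $(0,0,0;2n-2)$ or $(0,0,0;2n)$. Also, $y_n=u_i$ if and only if $\tau$ carries one with $k_i=1$, $k_\infty=2n-1$ and the other entries zero. Each $\tau$ carries at most one structure of these five types.*

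*(c) $w^{(n)}\wedge w^{(n+1)}$ does not depend on $\lambda$. It vanishes if and only if $\tau$ carries a structure of type $(0,0,0;2n)$.*

*Proof.* (a) The elements of $\mathcal W_n$ are the sections of a rank two bundle on $\mathbb P^1$ of degree $-1$. By Riemann–Roch there is a section $w\neq0$. Any two sections have zero wedge product, since this product is entire and vanishes at infinity.

Up to a constant,
$$w\wedge dw=g\,dh-h\,dg+g^2\,d\zeta/\zeta .$$
This form has at most simple poles at the $u_i$ and is regular at infinity. It is nonzero because $\rho$ is irreducible. Hence it equals $q\,d\lambda/P$.

A zero of $w$ at an ordinary point would be a double zero of $q$, which is impossible. So evaluation at such a point embeds $\mathcal W_n$ in a line. The bundles form a holomorphic family with a constant number of sections, which gives the holomorphic dependence on $u$.

(b) Let $f$ be the ratio of the components of $w^{(n)}$. At a puncture we may take $f=\ln\zeta+h/g$. If $df$ has a pole of order $k+1$ and $w\wedge dw$ has order $e$, then
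$$
k=2\,\mathrm{ord}\,g-1-e=\max(0,\ \mathrm{ord}\,g-\mathrm{ord}\,h).
$$
With the bounds on $g$ and $h$, this leaves only the following cases.

| puncture | $e$ | $(\mathrm{ord}\,g,\ k)$ |
|---|---|---|
| $u_i\neq y_n$ | $-1$ | $(0,0)$ |
| $u_i=y_n$ | $0$ | $(1,1)$ |
| $\infty\neq y_n$ | $0$ | $(n,2n-1)$ |
| $\infty=y_n$ | $1$ | $(n,2n-2)$ or $(n+1,2n)$ |

If $y_n$ is a puncture, $f$ is locally injective. So it is a Heun structure of the stated type.

Conversely, let $f$ have one of the five types. Take $q=1$ for the first two types and $q=\lambda-u_i$ for the others, and put $w=(q/(Pf'))^{1/2}(1,f)$. At each puncture $g$ is single valued, with the order shown in the table, and $\mathrm{ord}\,h\ge\mathrm{ord}\,g-k$. Thus the local monodromies are unipotent and $w\in\mathcal W_n$. By (a), $w$ is a multiple of $w^{(n)}$. This determines $y_n$ and proves uniqueness.

(c) The wedge product is entire and bounded. Up to a constant, it is the product of two coefficients at infinity: that of $\zeta^n$ in $g^{(n)}$, and that of $\zeta^{-n}$ in $h^{(n+1)}$. If the second vanishes, then $w^{(n+1)}\in\mathcal W_n$, so the first vanishes too. By the table, the first vanishes exactly for type $(0,0,0;2n)$. $\Box$

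Where the product in (c) is nonzero, the matrix $Y$ with rows $w^{(n)},w^{(n+1)}$ solves a system (1). Conversely, the rows of a fundamental matrix of (1) with monodromy $\rho$ lie in $\mathcal W_n$ and $\mathcal W_{n+1}$. Their Wronskians are constant multiples of the off-diagonal entries. Therefore $y_n$ is the solution in Theorem 1.

**Proposition 2.** *The pairs $(\tau,f)$, where $f$ is a Heun structure of a given type on $\tau$, correspond one to one to the multicurves of that type. For Fuchsian $\rho$ the correspondence is grafting.*

*Proof:* Section 4.

## 3 The Quantum Cohomology of $CP^2$

We recall some formulas from [6, 7]. Let $e_0,e_1,e_2$ be the standard basis of $H^*(CP^2)$. Put $(e_a,e_b)=\delta_{a+b,2}$ and $\hat\mu e_a=(a-1)e_a$. The potential is
$$
\mathcal F=\tfrac12(t_0^2t_2+t_0t_1^2)+t_2^{-1}\Phi(X),\qquad X=t_1+3\ln t_2,\qquad \Phi=\sum_{d\ge1}\frac{N_d\,e^{dX}}{(3d-1)!},
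$$
where $N_d$ counts rational plane curves of degree $d$ through $3d-1$ points. Let $U$ be quantum multiplication by the Euler field $E=t_0e_0+3e_1-t_2e_2$. At $t_0=t_1=0$, $t_2=t$,
$$
U=\begin{pmatrix}0&2\mathcal F_{12}&3\mathcal F_{22}\\ 3&\mathcal F_{11}&2\mathcal F_{12}\\ -t&3&0\end{pmatrix}. \tag{2}
$$

The eigenvalues $u_i$ of $U$ are the canonical coordinates. Let $v_i$ be orthonormal eigenvectors, and let $\Psi$ be the matrix with entries $\psi_{ia}=(v_i,e_a)$. Then
$$
dt=\sum_i\psi_{i0}v_i\,du_i,\qquad
\frac{\partial v_i}{\partial u_j}=\frac{\psi_{j2}\psi_{i0}-\psi_{j0}\psi_{i2}}{u_i-u_j}\,v_j\quad(j\ne i),\qquad
\sum_j\frac{\partial v_i}{\partial u_j}=0. \tag{3}
$$
This isomonodromic system continues $\Psi$ meromorphically to the universal covering of the space of configurations $u$. The Frobenius structure is regular exactly where $\Psi$ is holomorphic and $\psi_{00}\psi_{10}\psi_{20}\ne0$. By homogeneity, these conditions depend only on $\tau$.

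The second structure connection used in [4] is
$$
(U-\lambda)\,\partial_\lambda I=\hat\mu I,\qquad \partial_{u_i}I=-(v_i,\partial_\lambda I)\,v_i. \tag{4}
$$
Put $\phi=(I,e_0)$ and $\chi=(I,e_2)$. Then $(\phi,\chi)^T$ solves (1) with $n=1$, where
$$
A_i=\begin{pmatrix}-\psi_{i0}\psi_{i2}&\psi_{i0}^2\\-\psi_{i2}^2&\psi_{i0}\psi_{i2}\end{pmatrix},\qquad
\partial_{u_i}Y=-\frac{A_i}{\lambda-u_i}Y. \tag{5}
$$
The transcendent of $CP^2$, which has $\mu=-1$, is the zero of the lower off-diagonal entry.

At $t=0$, elimination in (4) gives
$$
(\lambda^3-27)\phi''+3\lambda^2\phi'+\lambda\phi=0. \tag{6}
$$
All four exponent differences are zero, and the equation is invariant under $\lambda\mapsto\omega\lambda$. The uniformizing equation of $\mathbb C\setminus\{\lambda^3=27\}$ has the same two properties. The two Schwarzian derivatives therefore differ by an invariant differential $c\,d\lambda^2/(\lambda^3-27)$, which forces $c=0$. So $\rho$ is the Fuchsian representation in Theorem 2, and the transcendent is $y_2$.

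For a solution $I$ of (4), the form $dp=(I,dt)-\phi\,d\lambda$ is closed, and $((U-\lambda)e_0,I)$ is constant. If this constant is zero, $p$ is a *homogeneous twisted period*. It is then a function on $\mathcal B$, holomorphic wherever $\Psi$ is. The constant equals $3$ for the solution $I=e_1$, which has $\phi=\chi=0$. Hence each solution $(\phi,\chi)$ gives exactly one homogeneous $I$.

Let $(\phi_i,\chi_i)$ be the solution which is holomorphic at $u_i$, reached from $o$ along the straight segment. At $\lambda=u_i$ it lies in $\ker A_i$, so the corresponding $I$ is a multiple of $v_i$. By (3), $dp$ vanishes along $\lambda=u_i$. Therefore
$$
W_i=\int_\lambda^{u_i}\phi_i\,d\lambda
$$
is a homogeneous twisted period.

At $t=0$ the function $\phi_i$ has no zeros. Indeed, a zero would be mapped by the uniformizing map to a parabolic fixed point. Along the segment, $\phi_i$ has constant argument by symmetry, so we can normalize $W_i(o)=\sqrt{-1}/3$.

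At $t=0$ the sum $\sum W_i$ is invariant under $\lambda\mapsto\omega\lambda$. Its $\lambda$-derivative is thus a solution of (6) with a double zero at $0$, and so it vanishes. Hence $\sum W_i\equiv\sqrt{-1}$. This defines the map $W=(W_0,W_1,W_2)$ of the conjecture.

## 4 Proof of Proposition 2 and Theorem 1

Suppose first that $\rho$ is Fuchsian. The marking identifies the universal covering $\tilde S$ with the upper half-plane $\mathbb H^+$, equivariantly and preserving orientation. At a puncture we use a real affine coordinate in which the local monodromy is $f\mapsto f+1$.

**Grafting gives Heun structures.** Near a puncture with $k$ ends, the grafted surface with the differential $df$ is a half-infinite cylinder in which $k$ slit planes have been inserted. This is the flat model of a pole of order $k+1$ (see [2]). So the end is a puncture, of the required type. The preimage of $\mathbb{RP}^1$ consists of two parallel copies of each curve of $L$. Hence the structure determines $L$.

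It remains to show that every Heun structure $f$ is a grafting. Let $R\subset S$ be the projection of $f^{-1}(\mathbb{RP}^1)$.

**Step 1: the complement of $R$.** At a puncture with $k=0$, the set $R$ is absent and $\mathrm{Im}f\to+\infty$. At a puncture with $k\geq1$, the set $R$ has $2k$ ends. The sectors between them are mapped bijectively onto neighbourhoods of $\infty$ in $\mathbb H^+$ and $\mathbb H^-$ alternately. Thus $R$ is a finite union of disjoint closed curves and arcs.

By these local models, the pull-back of the Poincaré metrics of $\mathbb H^\pm$ is complete on $S\setminus R$. So $f$ maps each component $C$ of $\tilde S\setminus f^{-1}(\mathbb{RP}^1)$ bijectively onto $\mathbb H^+$ or $\mathbb H^-$. We call $C$ positive or negative accordingly. Since $f$ is a local homeomorphism, it is also injective on the boundary of $C$ in $\tilde S$.

**Step 2: the curves of $R$ are essential.** Let $\gamma$ be a lift of one of them. Suppose that $f(\gamma)$ omits at most one point of $\mathbb{RP}^1$. Then the two adjacent components have no other boundary curve, so $\tilde S$ is conformally a sphere or a plane. This is impossible. Hence $f(\gamma)$ is an open arc with distinct endpoints $\xi,\eta$.

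If the curve is closed, its monodromy translates this arc. It is then hyperbolic, with fixed points $\xi,\eta$. If the curve is an arc, $\xi,\eta$ are the parabolic fixed points of its two ends. In both cases the curve is essential. Moreover $\xi,\eta$ are the endpoints of $\gamma$ itself in $\partial\mathbb H^+$, in the same order.

**Step 3: signs.** If $R$ is empty, $f$ is an equivariant isomorphism onto $\mathbb H^+$, and $L=\emptyset$. Otherwise, straighten $R$ to a union of geodesics with multiplicities. A component $C$ is either *thin*, lying between two parallel curves, or *thick*, corresponding to a complementary region $K$ of the lifted geodesics.

We claim that thick components are positive. Orient a boundary curve $\gamma$ of $C$ from $\xi$ to $\eta$, with $C$ on its left. The endpoints of the lifted geodesics are dense in $\partial\mathbb H^+$, so $K$ is not a half-plane. Hence another boundary curve of $C$ has an endpoint $\theta\neq\xi,\eta$, and $\theta$ lies on the positively oriented arc from $\eta$ to $\xi$.

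By Step 1, $\theta\notin f(\gamma)$. So $f(\gamma)$ is the positively oriented arc from $\xi$ to $\eta$, which has $\mathbb H^+$ on its left. As $f$ preserves orientation, $f(C)=\mathbb H^+$.

**Step 4: reconstruction.** Signs alternate across $R$, so each geodesic has even multiplicity $2m$. Let $L$ be the multicurve with multiplicities $m$.

Each thick component contains a copy of $K$, mapped by $f$ onto $K$. Consider two neighbouring copies, and send the endpoints of their common geodesic to $0$ and $\infty$. Between the copies lie a quadrant, $2m-1$ half-planes, and another quadrant. These form a sector of angle $2\pi m$. So $f$ is the grafting along $L$.

**The quasi-Fuchsian case.** Let $H$ be a quasiconformal homeomorphism which conjugates a Fuchsian representation to $\rho$. Replace $f$ by $H\circ f$, and pull back the complex structure by $H\circ f$. Punctures remain punctures.

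The map $H$ and the change of local coordinate satisfy Hölder estimates, so $H\circ f$ has moderate growth at each puncture. Hence its differential is meromorphic there. The type is unchanged, because $2k$ is the number of ends of the preimage of the limit set. The same construction with $H^{-1}$ gives the inverse correspondence. This proves Proposition 2. $\Box$

Theorem 1 follows from Propositions 1(b) and 2. The uniqueness in Proposition 1(b) shows that different multicurves give different points. $\Box$

## 5 Proof of Theorem 2

The monodromy was identified in Section 3.

The essential simple closed curves on $S$ are the $c_r$. The arcs from $p_\infty$ to another puncture are the $a_r$, and the essential arcs from $p_\infty$ to itself are the $\ell_r$. The curve $c_r$ can be made disjoint from $c_{r'}$, $a_{r'}$ or $\ell_{r'}$ only for $r'=r$. For $r\ne r'$, the arcs $\ell_r,\ell_{r'}$ can be made disjoint exactly when $a_r,a_{r'}$ have only $p_\infty$ in common, that is, for Farey neighbours. Part (a) is now Theorem 1(a) with $n=2$.

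For (b), let $\delta=w^{(1)}\wedge w^{(2)}$. By Propositions 1(c) and 2, $\delta$ vanishes exactly at the points $\mathrm{gr}(\ell_r+kc_r)$. Where $\Psi$ is holomorphic, the rows of the invertible matrix $Y$ in (5) lie in $\mathcal W_1$ and $\mathcal W_2$. So $\delta\ne0$ there.

Conversely, let $\delta\neq0$ at some point. By (5), the two coefficients at infinity used in Proposition 1(c), computed for the rows of $Y$, do not depend on $u$. The rows of $Y$ are therefore $w^{(1)}$ and $w^{(2)}$ multiplied by holomorphic nonvanishing factors. Hence the $A_i$ are holomorphic. So are $\psi_{i0}^2$, $\psi_{i2}^2$ and $\psi_{i1}^2=1-2\psi_{i0}\psi_{i2}$, and thus so is the meromorphic matrix $\Psi$.

By (5), $\psi_{i0}=0$ if and only if $y_1=u_i$. By Theorem 1 with $n=1$, this happens exactly at the points $\mathrm{gr}(a_r+kc_r)$. They are distinct from each other and from the points $\mathrm{gr}(\ell_r+kc_r)$, which are poles of $y_1$.

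At such a point let $j,l$ be the two indices other than $i$. We have $\psi_{i2}\ne0$, since $A_i\neq0$. Also $\psi_{j0}^2=-\psi_{l0}^2\neq0$, since the first column of $\Psi$ is nonzero and isotropic. Then (3) gives
$$
\frac{\partial\psi_{i0}}{\partial u_i}=-\psi_{i2}\,\psi_{j0}^2\Big(\frac1{u_j-u_i}-\frac1{u_l-u_i}\Big)\neq0. \tag{7}
$$
So the Jacobian of $u\mapsto t$ has a simple zero, and its kernel $\partial/\partial u_i$ is transversal to the critical locus. This is a fold. $\Box$

## 6 Proof of Theorem 3

### 6.1 The map $W$ at a branch point

On the slice $\lambda=0$, the gradients of $t_1,W_0,W_1$ in flat coordinates have determinant $\pm(\phi_0\chi_1-\phi_1\chi_0)$. This is constant, because the $A_i$ are traceless. It is nonzero, because different punctures have different parabolic fixed points. Thus $dt_1\wedge dW_0\wedge dW_1$ is a nonzero constant multiple of $dt_0\wedge dt_1\wedge dt_2$.

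Contract with $E$, using $Et_1=3$, $EW_i=0$ and (3). We obtain
$$
dW_0\wedge dW_1=c\,\psi_{00}\psi_{10}\psi_{20}\ \iota_E(du_0\wedge du_1\wedge du_2),\qquad c\ne0.
$$
So $W$ is a local isomorphism on $\mathcal N$. By (7), its Jacobian has a simple zero along the curve of $\mathcal B$ lying over a branch point. Along this curve $\partial_\lambda W=-(\phi_0,\phi_1,\phi_2)$, and the ratio $\phi_1/\phi_0$ is not constant.

Choose a point $Q_*$ of the curve at which this ratio is finite and not real. Then $W$ has a fold at $Q_*$. It maps a neighbourhood $O$ of $Q_*$ as a proper double covering onto a neighbourhood $O'$ of $W(Q_*)$, branched along a smooth curve $\Delta$. The tangent line of $\Delta$ at $W(Q_*)$ contains no nonzero real vector. Hence $z\mapsto\mathrm{Im}\,z$ is a local diffeomorphism from $\Delta$ to a real affine plane.

### 6.2 Proof of (i)

Let $Q\in\mathcal N$ be close to $Q_*$. By 6.1, a short segment in $O'$ with constant imaginary part joins $W(Q)$ to $\Delta$. We may assume that only its endpoint lies on $\Delta$. Its lift starting at $Q$ stays in $O$ and ends on the critical curve, which is outside $\mathcal N$.

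Call $\sigma\in\mathrm{Stab}^0$ generic if no nonzero class of the Grothendieck group has real central charge. By (S1), generic points are dense. By (S2), every segment with constant imaginary part which starts at $\mathcal Z(\sigma)$, for generic $\sigma$, lifts to $\mathrm{Stab}^0$. Applying $F$ lifts the whole segment to $\mathcal N$.

Lifts under the local isomorphism $W$ are unique. Therefore $F(\sigma)$ cannot be close to $Q_*$. By continuity, the image of $F$ misses a neighbourhood of $Q_*$, so it is not dense. $\Box$

### 6.3 Proof of (ii)

We construct a path from $o$ to a point over a branch point, along which $W$ stays in $\mathcal D$.

**Step 1: the path in the Frobenius manifold.** Put $D=27+2\Phi'-3\Phi''$. The associativity equation reads
$$D\,\Phi'''=6\Phi-33\Phi'+54\Phi''+\Phi''^2 .$$
We use the following facts from [5] and [17, §3.2]. The series $\Phi$ has a finite abscissa of convergence $X_0$, and $\Phi''(X_0)<\infty$. Moreover $D>0$ for $X<X_0$, and $D(X_0)=0$. The right-hand side above is positive and increasing, so $1/D$ is integrable up to $X_0$.

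Take $t_0=t_1=0$ and $t_2=t\in[0,t_*]$, where $t_*=e^{X_0/3}$. The matrix (2) is real and continuous on this interval, and
$$\det(e_0,Ue_0,U^2e_0)=D .$$
For $t<t_*$, multiplication by $e_2$ is therefore $b_0+b_1U+b_2U^2$, with $b_a=O(1/D)$. Its eigenvalues are the $\partial_tu_i$, so
$$
\partial_t\ln(u_i-u_j)=b_1+b_2(u_i+u_j)=O(1/D).
$$
Hence the eigenvalues remain distinct on the closed interval. In particular $u_0$ is real and $u_1=\bar u_2$ is not. The eigenvectors converge as $t\to t_*$, so by (3) the matrix $\Psi$ is holomorphic at the endpoint too.

Up to a nonzero constant, $D=\prod_i\psi_{i0}\prod_{i<j}(u_i-u_j)$. So some $\psi_{i0}$ vanishes at $t_*$. Only one of them can vanish, and $|\psi_{10}|=|\psi_{20}|$. Therefore $\psi_{00}$ is nonzero for $t<t_*$ and vanishes at $t_*$.

**Step 2: monotonicity of $W_0$.** Take $\lambda<u_0$ real. By conjugation symmetry and the normalization of the periods,
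$$\overline{W_0}=-W_0,\qquad \overline{W_1}=-W_2 .$$
Write $W_0=\sqrt{-1}\,\Pi$, where $\Pi=\int_\lambda^{u_0}\phi\,d\lambda$ and $(\phi,\chi)$ is a real solution. At $t=0$ we have $\phi>0$. We show that $\phi>0$ for all $t\in[0,t_*]$.

Put $s=-\lambda$. By (5) and (2),
$$
\frac{d\phi}{ds}=-\alpha\phi+\beta\chi,\qquad
\alpha=\sum_i\frac{\psi_{i0}\psi_{i2}}{u_i+s},\qquad
\beta=\sum_i\frac{\psi_{i0}^2}{u_i+s}=\frac{9+t(\mathcal F_{11}+s)}{\prod_i(u_i+s)} .
$$
At $s=-u_0$ the last numerator equals $\psi_{00}^2|u_1-u_0|^2$. It is positive at $t=0$, hence for all $t<t_*$ by Step 1. So $\beta>0$ for $\lambda<u_0$ and all $t\in[0,t_*]$. In particular, every zero of $\phi$ on this half-line is simple.

As $s\to+\infty$, we have uniformly in $t$
$$
\alpha=s^{-1}+O(s^{-2}),\qquad \beta\ge\mathrm{const}\cdot s^{-3}>0,\qquad \chi=\kappa s+O(1).
$$
Here $\kappa$ does not depend on $t$, by (5). It is nonzero, because the monodromies at $u_0$ and at $\infty$ have no common fixed vector.

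With the integrating factor $M=\exp\int\alpha\,ds\asymp s$, the equation becomes $(M\phi)'=M\beta\chi$. For large $s$ the right-hand side has the sign of $\kappa$, and modulus at least $\mathrm{const}/s$. Since $\phi>0$ at $t=0$, we get $\kappa>0$. Hence, uniformly in $t$,
$$
\phi\ge \mathrm{const}\cdot\frac{\ln s}{s}>0\qquad\text{for large } s. \tag{8}
$$

For $t<t_*$ we also have $\phi(u_0)\ne0$, because $(\phi,\chi)(u_0)$ is a nonzero multiple of $(\psi_{00},\psi_{02})$. Thus zeros of $\phi$ can enter the half-line at neither end, and being simple they cannot be created inside it. There are none at $t=0$, so there are none for $t<t_*$. There are none at $t_*$ either, since a simple zero would persist for nearby $t$.

**Step 3: conclusion.** By Step 2 and (8), $\Pi$ increases strictly from $0$ to $+\infty$ as $\lambda$ decreases from $u_0$ to $-\infty$. So there is a unique $\lambda(t)<u_0$ with $\Pi=1/3$. It is continuous on $[0,t_*]$, and $\lambda(0)=0$.

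Let $\Gamma(t)\in\mathcal B$ be the resulting path, which starts at $o$. It lies in $\mathcal N$ for $t<t_*$, while $\Gamma(t_*)\notin\mathcal N$. Since $\sum W_i=\sqrt{-1}$ and $\overline{W_1}=-W_2$,
$$
\mathrm{Im}\,W_i(\Gamma(t))=\tfrac13,\qquad i=0,1,2 .
$$
So $W(\Gamma(t))\in\mathcal D$ for all $t\in[0,t_*]$.

Suppose that $F$ exists. Then $F\circ W\circ\Gamma$ and $\Gamma$ are lifts of the same path, with the same initial point. They coincide for $t<t_*$, because $W$ is a local isomorphism on $\mathcal N$. By continuity they coincide at $t_*$. This gives $\Gamma(t_*)\in\mathcal N$, a contradiction. $\Box$

## References

[1] A. Bayer, E. Macrì, The space of stability conditions on the local projective plane, *Duke Math. J.* 160 (2011).

[2] C. Boissy, Connected components of the strata of the moduli space of meromorphic differentials, *Comment. Math. Helv.* 90 (2015).

[3] Yu. V. Brezhnev, A tau-function solution to the sixth Painlevé transcendent, arXiv:1011.1641.

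[4] T. Bridgeland, Stability conditions on a non-compact Calabi–Yau threefold, *Comm. Math. Phys.* 266 (2006).

[5] P. Di Francesco, C. Itzykson, Quantum intersection rings, in *The Moduli Space of Curves*, Birkhäuser (1995).

[6] B. Dubrovin, Painlevé transcendents in two-dimensional topological field theory, in *The Painlevé Property*, Springer (1999).

[7] B. Dubrovin, On almost duality for Frobenius manifolds, *Amer. Math. Soc. Transl.* 212 (2004).

[8] B. Dubrovin, A. Kapaev, A Riemann–Hilbert approach to the Heun equation, *SIGMA* 14 (2018).

[9] B. Dubrovin, M. Mazzocco, Monodromy of certain Painlevé VI transcendents and reflection groups, *Invent. Math.* 141 (2000).

[10] A. Eremenko, A. Gabrielov, Circular pentagons and real solutions of Painlevé VI equations, *Comm. Math. Phys.* 355 (2017).

[11] G. Faltings, Real projective structures on Riemann surfaces, *Compositio Math.* 48 (1983).

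[12] W. Goldman, Projective structures with Fuchsian holonomy, *J. Differential Geom.* 25 (1987).

[13] S. Guo, G. Tian, T. Xu, All-genus large-degree asymptotics for Gromov–Witten invariants of the projective plane, arXiv:2608.18883.

[14] S. Gupta, M. Mj, Meromorphic projective structures, grafting and the monodromy map, arXiv:1904.03804.

[15] D. Guzzetti, The singularity of Kontsevich's solution for $QH^*(CP^2)$, arXiv:math-ph/0301011.

[16] D. Guzzetti, Pole distribution of PVI transcendents close to a critical point, arXiv:1104.5066.

[17] A. Zinger, Some conjectures on the asymptotic behavior of Gromov–Witten invariants, arXiv:1610.02971.
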